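# All relations among $v$-adic Carlitz multiple polylogarithms, and the Chang–Chen–Mishiba conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v$ be any finite place of $K=\mathbb F_q(\theta)$. We determine all linear and algebraic relations among $v$-adic Carlitz multiple polylogarithms at algebraic points, in terms of the $K$-linear relations in depth one. We then prove the conjecture of Chang, Chen and Mishiba that the algebra of $v$-adic multiple zeta values is the quotient of the $\infty$-adic one by $\zeta_A(q-1)$. This gives its dimension and an explicit basis in every weight.

## 1. Introduction

Let $q$ be a power of a prime $p$, and put $A=\mathbb F_q[\theta]$, $K=\mathbb F_q(\theta)$, $K_\infty=\mathbb F_q((1/\theta))$, with $|\theta|_\infty=q$. Fix a finite place $v$ and embeddings of $\overline K$ into $\mathbb C_\infty$ and $\mathbb C_v$. Put
$$\mathcal O=\{u\in\overline K:|u|_v\le1\},\qquad \mathfrak m=\{u\in\overline K:|u|_v<1\}.$$
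With $L_i=\prod_{j=1}^i(\theta-\theta^{q^j})$, the Carlitz multiple polylogarithm of index $\mathfrak s=(s_1,\dots,s_r)$ is
$$\mathrm{Li}_{\mathfrak s}(\mathbf u)=\sum_{i_1>\dots>i_r\ge0}\frac{u_1^{q^{i_1}}\cdots u_r^{q^{i_r}}}{L_{i_1}^{s_1}\cdots L_{i_r}^{s_r}}.$$
Its weight is $\sum s_j$ and its depth is $r$. For $\mathbf u\in\mathfrak m\times\mathcal O^{r-1}$ it converges in $\mathbb C_v$ to a value $\mathrm{Li}_{\mathfrak s}(\mathbf u)_v$. Let $\mathcal L_v$ be the $K$-span of $1$ and these values.

Let $\mathcal Z_\infty$ be the $K$-span of $1$ and Thakur's multiple zeta values $\zeta_A(\mathfrak s)$ [Th04]. Let $\mathcal Z_v$ be the $K$-span of $1$ and the $v$-adic multiple zeta values $\zeta_A(\mathfrak s)_v$ of Chang and Mishiba [CM]. A subscript $w$ denotes the span of the values of weight $w$, and a bar denotes the $\overline K$-span. We write $\tilde\pi$ for the Carlitz period.

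### Previous results

* Tsui [Ts] proved for every $v$ that $\overline{\mathcal L}_v$ and $\overline{\mathcal Z}_v$ are graded by weight, and that their $\overline K$-linear relations come from $K$-linear ones. He reports that Adam and Estienne [AE] obtained this independently. Chen [Che] had treated $\deg v=1$. These theorems do not say which relations hold within a weight.
* Matsuzuki [Ma, Theorem 1.1] treated $\deg v=1$ and finite families of polylogarithms that are closed under consecutive subtuples, with arguments in $K\cap\mathfrak m$ satisfying $|u_j|_\infty<q^{s_jq/(q-1)}$. He proved that the $v$-adic values have transcendence degree one less than the $\infty$-adic values together with $\tilde\pi$.
* Chang, Chen and Mishiba [CCM22] proved that $\zeta_A(\mathfrak s)\mapsto\zeta_A(\mathfrak s)_v$ defines an algebra homomorphism $\overline{\mathcal Z}_\infty\to\overline{\mathcal Z}_v$ that kills $\zeta_A(q-1)$. They conjectured that $\zeta_A(q-1)$ generates the kernel. Since $\dim\mathcal Z_{\infty,w}$ is known [CCM23, IKLNP], their theorem bounds $\dim\mathcal Z_{v,w}$ from above. To my knowledge the conjecture was open for every $v$.

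### New results

The place $v$ is arbitrary throughout.

**Theorem A.** *For each $s\ge1$ let $B_s\subset\mathfrak m$ be such that the numbers $\mathrm{Li}_s(u)_v$, $u\in B_s$, are linearly independent over $K$.*

1. *The number $1$ and all the values $\mathrm{Li}_{\mathfrak s}(\mathbf u)_v$ with $u_j\in B_{s_j}$, over all indices $\mathfrak s$, are linearly independent over $\overline K$.*
2. *If every $B_s$ is maximal, the values of weight $w$ in (1) form a $K$-basis of $\mathcal L_{v,w}$.*
3. *The values $\mathrm{Li}_s(u)_v$ with $p\nmid s$ and $u\in B_s$ are algebraically independent over $\overline K$.*
4. *$\mathcal L_v$ is a polynomial ring over $K$, on explicit values indexed by powers of Lyndon words (Theorem 4.2).*

Parts (1) and (2) contain the main theorem of [Ts]. Part (3) is the $v$-adic analogue of theorems of Papanikolas [Pa] and Chang–Yu [CY].

In §3 we extend $\mathrm{Li}_{\mathfrak s}(\mathbf u)_v$ to all $\mathbf u\in\mathcal O^r$ by analytic continuation. The next two theorems use this extension.

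**Theorem B.** *Let $W$ be a set of tuples $((s_1,u_1),\dots,(s_r,u_r))$ with $u_j\in\mathcal O$ and $|u_j|_\infty<q^{s_jq/(q-1)}$. Assume that $W$ is closed under deleting the first entry. Then $\mathrm{Li}_{\mathfrak s}(\mathbf u)\mapsto\mathrm{Li}_{\mathfrak s}(\mathbf u)_v$ induces an isomorphism*
$$\overline K[\tilde\pi,\ \mathrm{Li}_{\mathfrak s}(\mathbf u):(\mathfrak s,\mathbf u)\in W]\big/(\tilde\pi)\ \cong\ \overline K[\mathrm{Li}_{\mathfrak s}(\mathbf u)_v:(\mathfrak s,\mathbf u)\in W].$$

For finite $W$, Krull's principal ideal theorem then shows that the transcendence degree drops by exactly one. So Theorem B contains Matsuzuki's theorem. It extends that theorem to all places and to $v$-integral algebraic points, and it identifies the ideal of relations.

**Theorem C.**

1. *The Chang–Chen–Mishiba conjecture holds:*
$$\mathcal Z_v\cong\mathcal Z_\infty/(\zeta_A(q-1)),\qquad \overline{\mathcal Z}_v\cong\overline{\mathcal Z}_\infty/(\zeta_A(q-1)).$$
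*In particular the relations among $v$-adic multiple zeta values do not depend on $v$.*
2. *We have*
$$\sum_{w\ge0}\dim_K\mathcal Z_{v,w}\,x^w=\frac{(1-x^{q-1})(1-x^q)}{1-x-x^2-\dots-x^q}.$$
3. *Put $\epsilon(s)=1$ if $(q-1)\mid s$, and $\epsilon(s)=0$ otherwise. A basis of $\mathcal Z_{v,w}$ is*
$$\mathrm{Li}_{\mathfrak s}(\theta^{qj_1},\dots,\theta^{qj_r})_v,\qquad s_1+\dots+s_r=w,\quad \epsilon(s_i)\le j_i<s_i/q .$$
4. *$\mathcal Z_v$ is a polynomial ring over $K$.*

Mishiba [Mi] constructed a Hopf algebra structure on $\mathcal Z_\infty/(\zeta_A(q-1))$. By (1), $\mathcal Z_v$ is therefore a Hopf algebra, as he conjectured. For the $\infty$-adic counterpart of (4), see Lai [La].

Thakur [Th04] also defined interpolated $v$-adic values
$$\zeta_v^{\rm Th}(\mathfrak s)=\sum_{i_1>\dots>i_r\ge0}\tilde S_{i_1}(s_1)\cdots\tilde S_{i_r}(s_r),$$
where $\tilde S_i(s)=\sum a^{-s}$, summed over monic $a\in A$ of degree $i$ prime to $v$. In depth one these are Goss's $v$-adic zeta values, which Yu [Yu] proved transcendental when $(q-1)\nmid s$.

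**Corollary D.** *Let $\mathfrak s$ run over the indices with no entry divisible by $q-1$. Then $1$ and the $\zeta_A(\mathfrak s)_v$ are linearly independent over $\overline K$. Those for which $\mathfrak s$ is a Lyndon word with some entry prime to $p$ are algebraically independent. The same holds for the $\zeta^{\rm Th}_v(\mathfrak s)$. In particular, Goss's $v$-adic zeta values at the positive integers divisible by neither $p$ nor $q-1$ are algebraically independent.*

### Method

We deform each value to a formal series in $1/t$ whose definition does not involve $v$, and we find the relations among these series (§2). We then continue the series $v$-adically to $t=\theta$ and prove that relations among the values lift to relations among the series (§3). Finally we compare with the $\infty$-adic solutions of the same difference equations (§5).

The deformation series go back to [Pa, AT09, Cha]. The variable $1/v(t)$ and the factorization in Lemma 3.1 come from [Che, Ts]. The proof of the lifting theorem adapts that of Anderson, Brownawell and Papanikolas [ABP]. It lifts relations to the series themselves, whereas [Ts] lifts them to trace coordinates. A comparison of the two places through a common difference equation also underlies [Ma].

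## 2. Formal series

Put $k=\mathbb F_q(t)$ and $F=\overline K(t)$. The twist $f^{(n)}$ raises coefficients to the power $q^n$ and fixes $t$. The subfield of $F$ fixed by twisting is $k$. Let
$$R=k\otimes_{\mathbb F_q}\mathcal O=\{Q/a:\ Q\in\mathcal O[t],\ 0\ne a\in\mathbb F_q[t]\}\subset F.$$
This ring is stable under all twists, and its elements are regular at $t=\theta$.

A *letter* is a pair $x=(s,Q)$ with $s\ge1$ and $Q\in R$. We write $|x|=s$ and $Q_x=Q$. A *word* $\mathfrak w=x_1\cdots x_r$ has depth $r$ and weight $|\mathfrak w|=\sum|x_j|$. The empty word $\emptyset$ is a prefix of every word. An *alphabet* is a set $B$ of letters, and a *$B$-word* is a word with letters in $B$. We put $B_s=\{Q:(s,Q)\in B\}$.

Let $\mathbb L_i=\prod_{j=1}^i(t-\theta^{q^j})$. Put $G(\emptyset)=1$, and for $\mathfrak w=(s_1,Q_1)\cdots(s_r,Q_r)$ put
$$G(\mathfrak w)=\sum_{i_1>\dots>i_r\ge0}\ \prod_{j=1}^r\frac{Q_j^{(i_j)}}{\mathbb L_{i_j}^{s_j}}\ \in\overline K((1/t)).\tag{2.1}$$
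The sum converges $1/t$-adically and is $k$-multilinear in the $Q_j$. It satisfies the following identities.

**Difference equation.** Separate the terms with last index $0$ and use $\mathbb L_{i+1}=(t-\theta^q)\mathbb L_i^{(1)}$. This gives
$$G(\mathfrak ax)^{(-1)}=(t-\theta)^{-|\mathfrak ax|}\,G(\mathfrak ax)+(t-\theta)^{-|\mathfrak a|}\,Q_x^{(-1)}\,G(\mathfrak a).\tag{2.2}$$
For a finite prefix-closed set $W$ of words, we write (2.2) as $G_W^{(-1)}=\Phi_WG_W$. Here $G_W$ is the column $(G(\mathfrak w))_{\mathfrak w\in W}$, and $\Phi_W$ is triangular with diagonal entries $(t-\theta)^{-|\mathfrak w|}$.

**Products.** Put $(s,Q)\diamond(s',Q')=(s+s',QQ')$. The harmonic product has unit $\emptyset$ and is defined by
$$x\mathfrak a*y\mathfrak b=x(\mathfrak a*y\mathfrak b)+y(x\mathfrak a*\mathfrak b)+(x\diamond y)(\mathfrak a*\mathfrak b).$$
Let $\mathrm{Fr}(s,Q)=(ps,Q^p)$, applied to words letter by letter. Then
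$$G(\mathfrak a)G(\mathfrak b)=G(\mathfrak a*\mathfrak b),\qquad G(\mathfrak a)^p=G(\mathrm{Fr}\,\mathfrak a).\tag{2.3}$$

**Summation by parts.** Define the $k$-linear map $\delta_sf=f^{(1)}-(t-\theta)^sf$. For $f\in R$ put $g_i=((t-\theta)^sf)^{(i)}/\mathbb L_i^s$. Then $g_{i+1}=(f^{(1)})^{(i)}/\mathbb L_i^s$, so
$$\sum_{a>i>b}(\delta_sf)^{(i)}/\mathbb L_i^s=g_a-g_{b+1}\qquad(a>b\ge-1).$$
Also $g_a\to0$ as $a\to\infty$. Hence
$$G\big(\mathfrak a\,(s,\delta_sf)\,\mathfrak b\big)=T_1-T_2,\tag{2.4}$$
where
$$T_1=\begin{cases}G\big(\mathfrak a'\,(x\diamond(s,(t-\theta)^sf))\,\mathfrak b\big)&\mathfrak a=\mathfrak a'x,\\0&\mathfrak a=\emptyset,\end{cases}\qquad
T_2=\begin{cases}G\big(\mathfrak a\,((s,f^{(1)})\diamond y)\,\mathfrak b'\big)&\mathfrak b=y\mathfrak b',\\(t-\theta)^sf\,G(\mathfrak a)&\mathfrak b=\emptyset.\end{cases}$$

**Lemma 2.1.** *Suppose that $B_s$ spans $R/\delta_sR$ over $k$ for every $s$. Then every $G(\mathfrak w)$ is a finite sum*
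$$\sum c_{\mathfrak b}G(\mathfrak b)+(t-\theta)\sum f_{\mathfrak c}G(\mathfrak c),\qquad c_{\mathfrak b}\in k,\ f_{\mathfrak c}\in R.$$
*Here $\mathfrak b$ and $\mathfrak c$ are $B$-words of depth at most that of $\mathfrak w$, and $|\mathfrak b|=|\mathfrak w|$.*

*Proof.* By multilinearity we may assume that $\mathfrak w$ is a $B$-word or contains a letter $(s,\delta_sf)$. In the second case apply (2.4) and induct on the depth. ∎

**Lemma 2.2.** *The set $\mathfrak m$ spans $R/\delta_sR$ over $k$.*

*Proof.* We have $R/k\mathfrak m=k\otimes\overline{\mathbb F}_q=\overline{\mathbb F}_q(t)$. On this quotient $\delta_s$ raises degrees by $s$, so it is injective. It preserves each finite-dimensional $k$-space $\mathbb F_{q^n}(t)$ that contains the residue class of $\theta$. Hence it is surjective on the quotient. ∎

**Proposition 2.3.** *Suppose that for every $s$ the elements of $B_s$ are $k$-linearly independent modulo $\delta_sR$. Then the series $G(\mathfrak w)$, for all $B$-words $\mathfrak w$, are linearly independent over $F$.*

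*Proof.* We first show that if $f\in F$ and $\delta_sf\in R$, then $f\in R$. After multiplying by a nonzero element of $\mathbb F_q[t]$, we may assume that $\delta_sf\in\mathcal O[t]$ and that $f$ has no pole in $\overline{\mathbb F}_q$. If $\alpha\in\overline K$ is a pole of $f$, then $\alpha^q$ is a pole of $f^{(1)}=(t-\theta)^sf+\delta_sf$, hence of $f$. There are finitely many poles, so this forces $\alpha\in\overline{\mathbb F}_q$. Thus $f$ is a polynomial. Its $v$-adic Gauss norm satisfies $\|f\|^q\le\max(\|f\|,1)$, so $f\in\mathcal O[t]$.

Now suppose that $\sum c_{\mathfrak a}G(\mathfrak a)=0$ is a nontrivial relation among $B$-words. Choose it with the largest depth $r$ minimal, and then with as few terms of depth $r$ as possible. Clearly $r\ge1$. Normalize so that $c_{\mathfrak w}=1$ for some word $\mathfrak w=\mathfrak a_0x_0$ of depth $r$.

Twist the relation by $-1$ and multiply by $(t-\theta)^{|\mathfrak w|}$. By (2.2) we get a relation with coefficients
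$$c'_{\mathfrak a}=(t-\theta)^{|\mathfrak w|-|\mathfrak a|}\Big(c_{\mathfrak a}+\sum_{x\in B}c_{\mathfrak ax}Q_x\Big)^{(-1)}.$$
It has no new terms of depth $\ge r$, and $c'_{\mathfrak w}=1$. Minimality gives $c'=c$.

Let $\mathfrak a$ have depth $r$ and $c_{\mathfrak a}\neq0$. Comparing degrees in $c'_{\mathfrak a}=c_{\mathfrak a}$ gives $|\mathfrak a|=|\mathfrak w|$, and then $c_{\mathfrak a}\in k$. Put $s=|x_0|$ and $f=(t-\theta)^{-s}c_{\mathfrak a_0}$. The equation $c'_{\mathfrak a_0}=c_{\mathfrak a_0}$ now reads
$$\delta_sf=\sum_{x\in B,\ |x|=s}c_{\mathfrak a_0x}Q_x .$$
By the first paragraph $f\in R$. This contradicts the independence of $B_s$. ∎

## 3. Continuation and a lifting theorem

Let $v(X)\in\mathbb F_q[X]$ be the monic irreducible polynomial of the place $v$, and let $d$ be its degree. Put $\varpi=v(\theta)$ and $z=1/v(t)$.

The field $\mathbb C_v((1/t))$ is a totally ramified extension of $\mathbb C_v((z))$ with basis $1,t,\dots,t^{d-1}$. Twisting fixes $z$, so it acts coordinatewise. Let $\mathbb E\subset\mathbb C_v[[z]]$ be the ring of entire series. For $\eta\ge1$ we use the multiplicative norm $\|\sum a_iz^i\|_\eta=\max|a_i|_v\eta^i$ on $\mathbb E[1/z]$. Put
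$$\mathcal S=\bigoplus_{j<d}\mathbb E[1/z]\,t^j\ \cong\ \mathbb E[1/z][X]/(v(X)-1/z).$$
This is a subring of $\mathbb C_v((1/t))$ that contains $\mathbb C_v[t]$ and is stable under twists.

For $\xi\in\mathbb C_v$ with $v(\xi)\ne0$, the substitution $t=\xi$, $z=1/v(\xi)$ defines a ring homomorphism $f\mapsto f(\xi)$ on $\mathcal S$. It satisfies $f^{(n)}(\xi^{q^n})=f(\xi)^{q^n}$. Evaluation at $\theta$ extends to the ring
$$\mathcal S_\theta=\{f/g:\ f,g\in\mathcal S,\ g(\theta)\neq0\}\supset R.$$

Let $\omega=\prod_{j\ge1}(1-\varpi^{q^j}z)\in\mathbb E$. Then $\omega(\theta)\ne0$ and $v(t)\,\omega^{(-1)}=(v(t)-\varpi)\,\omega$.

**Lemma 3.1.** *For every word $\mathfrak w$ there are $n\geq 0$ and $0\ne a\in\mathbb F_q[t]$ with $a\,\omega^nG(\mathfrak w)\in\mathcal S$. In particular $G(\mathfrak w)\in\mathcal S_\theta$. If $\mathfrak w=(s_1,u_1)\cdots(s_r,u_r)$ with $\mathbf u\in\mathfrak m\times\mathcal O^{r-1}$, then $G(\mathfrak w)(\theta)=\mathrm{Li}_{\mathfrak s}(\mathbf u)_v$.*

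*Proof.* By Lemmas 2.1 and 2.2 it suffices to treat the words in the last sentence. Let $w=|\mathfrak w|$, and put
$$y_j=\frac{1-\varpi^{q^j}z}{t-\theta^{q^j}}=z\,\frac{v(t)-v(\theta^{q^j})}{t-\theta^{q^j}}.$$
The last fraction lies in $\mathcal O[t]$ and has degree $d-1$. Division with remainder by $v(t)$ shows that the matrix of multiplication by $y_j$ has entries in $\mathcal O+\mathcal Oz$. Since $\omega/\mathbb L_i=\omega^{(i)}y_1\cdots y_i$, we have
$$\omega^wG(\mathfrak w)=\sum_{i_1>\dots>i_r\ge0}\ \prod_ju_j^{q^{i_j}}\big(\omega^{(i_j)}y_1\cdots y_{i_j}\big)^{s_j}.$$

The coordinates of the general term have norm at most $\|\omega\|_\eta^w\,\eta^{wi_1}|u_1|_v^{q^{i_1}}$, which tends to $0$. So the sum converges coordinatewise for every norm $\|\cdot\|_\eta$. Each coefficient of the partial sums is eventually constant, so the limit equals the $z$-adic one. Thus $\omega^wG(\mathfrak w)\in\mathcal S$, and it can be evaluated at $\theta$ term by term. ∎

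For every word we now define
$$\mathrm{Li}_v(\mathfrak w)=G(\mathfrak w)(\theta)\in\mathbb C_v.$$
For letters $(s_j,u_j)$ with $u_j\in\mathcal O$, this is the extension of $\mathrm{Li}_{\mathfrak s}(\mathbf u)_v$ used in Theorems B and C.

Multilinearity, (2.3) and (2.4) all specialize at $t=\theta$. In (2.4) the term $T_2$ specializes to $0$ when $\mathfrak b=\emptyset$. By Lemmas 2.1 and 2.2, $\mathcal L_{v,w}$ is the $K$-span of all $\mathrm{Li}_v(\mathfrak w)$ with $|\mathfrak w|=w$.

**Theorem 3.2.** *Put $\xi_i=\theta^{q^{-i}}$. Let $\psi\in\mathcal S^n$ be a column with $b\,\psi^{(-1)}=\Phi\psi$, where $0\neq b\in\mathbb F_q[t]$ and $\Phi\in\mathrm{Mat}_n(\overline K[t])$. Assume $\det\Phi(\xi_i)\ne0$ for all $i\ge1$. If a row $\rho\in\overline K^n$ satisfies $\rho\psi(\theta)=0$, then there is a row $P\in\overline K[t]^n$ with $P\psi=0$ and $P(\theta)=\rho$.*

*Proof.* **Step 0: reduction.** We may assume $\psi\ne0$. Let the column $\psi'$ be a basis of the free $\overline K[t]$-module spanned by the entries of $\psi$. Write $\psi'=S\psi$ and $\psi=T\psi'$ with polynomial matrices, so that $ST=I$.

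Then $b\psi'^{(-1)}=\Phi'\psi'$ with $\Phi'=S^{(-1)}\Phi T$, and $\Phi T=T^{(-1)}\Phi'$. The matrix $\Phi T$ has full column rank at $\xi_i$, so $\Phi'(\xi_i)$ is invertible. If the entries of $\psi'(\theta)$ are $\overline K$-independent, then $\rho T(\theta)=0$, and $P=\rho-\rho TS$ is as required.

It therefore suffices to assume that the entries of $\psi$ are $F$-independent and that $\rho\psi(\theta)=0$ with $\rho\ne0$, and to reach a contradiction. Below, $N$ is a large integer and all constants are independent of $N$.

**Step 1: an auxiliary function.** Let $M/K$ be a finite extension containing the entries of $\rho$ and the coefficients of $\Phi$. Choose an effective divisor $\mathfrak D$ of $M$ that bounds the poles of these elements and of $\theta$. For real $c\ge0$, let $H(c)$ consist of $0$ and the elements $x$ of the perfect closure of $M$ with $\operatorname{div}x\ge-c\mathfrak D$.

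Each $H(c)$ is an $\mathbb F_q$-space. We have $H(c)H(c')\subset H(c+c')$ and $H(c)^{1/q}=H(c/q)$. We use two further facts.

* (a) For fixed $c$, the value $|x|_v$ is bounded above and away from $0$ on $H(c)\setminus\{0\}$. Indeed, $\operatorname{div}x+c\mathfrak D$ is effective of degree $c\deg\mathfrak D$.
* (b) For an integer $c\ge1$, Riemann–Roch gives $\dim_{\mathbb F_q}\big(H(c)\cap M^{q^{-2N}}\big)=cq^{2N}\deg\mathfrak D+O(1)$, with degrees taken over $\mathbb F_q$.

Put $\Phi_0=I$ and $\Phi_i=\Phi^{(1-i)}\cdots\Phi^{(-1)}\Phi$, so that $b^i\psi^{(-i)}=\Phi_i\psi$. Put $\rho_i=\rho^{(-i)}\Phi_i(\xi_i)$. Then
$$\rho_i\psi(\xi_i)=b(\xi_i)^i\,(\rho\psi(\theta))^{q^{-i}}=0.$$
Also $\rho_i\ne0$, because $\det\Phi^{(-j)}(\xi_i)=(\det\Phi(\xi_{i-j}))^{q^{-j}}\neq0$ for $0\le j<i$. Let $e$ bound the degrees of the entries of $\Phi$. The entries of $\Phi^{(-j)}(\xi_i)$ lie in $H(q^{-j}+eq^{-i})$. Hence those of $\rho_i$ lie in $H(e+2)\cap M^{q^{-i}}$.

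Let $D=\lfloor(1-\frac1{2n})N\rfloor$ and $c=2n(e+3)$. Consider rows $P$ of $n$ polynomials of degree at most $D$, with coefficients in $H(c)\cap M^{q^{-2N}}$. We require $P(\xi_i)$ to be a multiple of $\rho_i$ for $N<i\le2N$.

For each $i$ this is the vanishing of $n-1$ minors of size $2$ of the matrix with rows $P(\xi_i)$ and $\rho_i$. These minors are $\mathbb F_q$-linear in $P$. Since $Dq^{-i}\le1$, they lie in $H(c+e+3)\cap M^{q^{-2N}}$. We have
$$n(D+1)c-(n-1)N(c+e+3)\ \ge\ (e+3)N.$$
So by (b) there is a nonzero solution $P$ when $N$ is large.

Put $E=P\psi\in\mathcal S$. Then $E\ne0$, and $E(\xi_i)=0$ for $N<i\le2N$. Write
$$E=\lambda t^m+(\text{lower powers of }t),\qquad\lambda\in\mathbb C_v^\times,\quad m\le D+O(1).$$

**Step 2: $|\lambda|_v$ is bounded away from $0$.** The $n+1$ rows $P^{(-j)}\Phi_j$, $0\le j\le n$, are linearly dependent. By Cramer's rule they satisfy a nontrivial relation whose nonzero coefficients $a_j$ are, up to sign, minors of the matrix they form. The $a_j$ are thus polynomials with coefficients in $H(c_1)$, for a constant $c_1$.

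Applying the relation to $\psi$ gives $\sum_ja_jb^jE^{(-j)}=0$. All the $E^{(-j)}$ have degree $m$ in $t$. Taking the terms of highest degree gives
$$\sum_{j\in J}\alpha_j\lambda^{q^{-j}}=0,\qquad \emptyset\neq J\subset\{0,\dots,n\},\quad\alpha_j\in H(c_1)\setminus\{0\}.$$
Two terms of this sum have the same absolute value. The claim follows from (a).

**Step 3: counting zeros.** Let $\mathrm{Nm}$ be the norm from $\mathbb C_v((1/t))$ to $\mathbb C_v((z))$. It maps $\mathcal S$ into $\mathbb E[1/z]$ and principal units to principal units, and $\mathrm{Nm}(t)=\pm(1/z-v(0))$. Therefore $g=z^m\,\mathrm{Nm}(E)$ lies in $\mathbb E$ and has constant term $\pm\lambda^d$.

Take $\eta=|\varpi|_v^{-1}>1$. Multiplication by any power of $t$ has a matrix over $\mathbb F_q[1/z]$, whose entries have norm at most $1$. The coefficients of $P$ are bounded by (a). So $\|\mathrm{Nm}(E)\|_\eta=O(1)$, and
$$\|g\|_\eta=O(\eta^D).$$

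By Cayley–Hamilton, $E$ divides $\mathrm{Nm}(E)$ in $\mathcal S$. So $g$ vanishes at the $N$ distinct points $z_i=\varpi^{-q^{-i}}$, $N<i\le2N$. These satisfy $|z_i|_v=\eta^{q^{-i}}$. Write $g=g_1\prod(z-z_i)$ with $g_1\in\mathbb E$. Bounding $\|g_1\|_\eta$ below by its constant term gives
$$\|g\|_\eta\ \ge\ \eta^N\,\frac{|\lambda|_v^d}{\prod|z_i|_v}\ \ge\ \eta^{N-1}|\lambda|_v^d .$$
Since $N-D\to\infty$, the two bounds contradict Step 2. ∎

**Corollary 3.3.** *Let $W$ be a finite prefix-closed set of words. If $\sum_Wc_{\mathfrak w}\mathrm{Li}_v(\mathfrak w)=0$ with $c_{\mathfrak w}\in\overline K$, then $\sum_WP_{\mathfrak w}G(\mathfrak w)=0$ for some $P_{\mathfrak w}\in\overline K[t]$ with $P_{\mathfrak w}(\theta)=c_{\mathfrak w}$.*

*Proof.* Choose $n\ge\max_W|\mathfrak w|$ and $0\ne a\in\mathbb F_q[t]$ such that $\psi=a\omega^nG_W$ has entries in $\mathcal S$ and $a$ clears the denominators of all the letters. Then
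$$a\,v(t)^n\,\psi^{(-1)}=a\,(v(t)-\varpi)^n\,\Phi_W\,\psi .$$
The matrix on the right is polynomial, because $t-\theta$ divides $v(t)-\varpi$. It is invertible at each $\xi_i$ with $i\geq1$, because $a(\xi_i)\neq0$ and $v(\xi_i)=\varpi^{q^{-i}}\ne\varpi$. Apply Theorem 3.2. ∎

## 4. Proof of Theorem A

Let $V_s=\{\mathrm{Li}_v((s,Q)):Q\in R\}$, a $K$-vector space. Call an alphabet $B$ *free* if for each $s$ the values of its letters of weight $s$ are $K$-linearly independent. Call it *complete* if these values form a basis of $V_s$ for each $s$. Every free alphabet lies in a complete one.

**Theorem 4.1.**

1. *The map $Q\mapsto\mathrm{Li}_v((s,Q))$ has kernel $\delta_sR$.*
2. *If $B$ is free, the values of the $B$-words are linearly independent over $\overline K$.*
3. *If $B$ is complete, every $\mathrm{Li}_v(\mathfrak w)$ is a $K$-linear combination of values of $B$-words of the same weight and no greater depth.*

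*Proof.* By Corollary 3.3, the conclusion of (2) holds for every alphabet that satisfies the hypothesis of Proposition 2.3. Applying this to a single letter shows that the kernel in (1) is contained in $\delta_sR$. The reverse inclusion is (2.4).

Thus $R/\delta_sR\cong V_s$, compatibly with the isomorphism $k\cong K$, $t\mapsto\theta$. So free alphabets satisfy the hypothesis of Proposition 2.3, which gives (2). Complete alphabets satisfy the hypothesis of Lemma 2.1, which gives (3). ∎

The rewriting in (3) uses only multilinearity and (2.4). Hence **every $\overline K$-linear relation among the values $\mathrm{Li}_v(\mathfrak w)$ follows from multilinearity and summation by parts.**

For algebraic relations we use Radford's description of shuffle algebras [Ra]. Recall that a Lyndon word on a totally ordered alphabet is a nonempty word that is lexicographically smaller than each of its proper nonempty suffixes.

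**Theorem 4.2.** *Let $B$ be a free alphabet with $\mathrm{Fr}(B)\subset B$, totally ordered so that $\mathrm{Fr}$ is increasing. Let $\mathcal T$ be the set of concatenation powers $\mathfrak l^{p^e}$, where $e\ge0$ and $\mathfrak l$ is a Lyndon $B$-word that is not the image under $\mathrm{Fr}$ of a $B$-word.*

*Then the values $\mathrm{Li}_v(\mathfrak t)$, $\mathfrak t\in\mathcal T$, are algebraically independent over $\overline K$. The monomials in them are in weight-preserving bijection with the $B$-words. If $B$ is complete, these values generate the $K$-algebra $\mathcal L_v$.*

*Proof.* Every $B$-word factors uniquely as $\mathfrak w=\mathfrak l_1^{n_1}\cdots\mathfrak l_m^{n_m}$ with Lyndon words $\mathfrak l_1>\dots>\mathfrak l_m$. Write $n_i=\sum_en_{ie}p^e$ in base $p$, and put
$$M_{\mathfrak w}=\prod_{i,e}\mathrm{Li}_v(\mathfrak l_i^{p^e})^{n_{ie}}.$$
Every Lyndon $B$-word is uniquely of the form $\mathrm{Fr}^j\mathfrak l$ with $\mathfrak l$ as in the statement. By (2.3), $\mathrm{Li}_v((\mathrm{Fr}^j\mathfrak l)^{p^e})=\mathrm{Li}_v(\mathfrak l^{p^e})^{p^j}$. Expanding exponents in base $p$ shows that the $M_{\mathfrak w}$ run exactly once through the formal monomials in the $\mathrm{Li}_v(\mathfrak t)$.

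Over $\mathbb Z$, take the shuffle product of $n_i$ copies of each $\mathfrak l_i$. Its largest word is $\mathfrak w$, with coefficient $\prod n_i!$ ([Ra]; [Re, Theorem 6.1]). In particular the largest word in the shuffle of $p^e$ copies of $\mathfrak l_i$ is $\mathfrak l_i^{p^e}$, with coefficient $(p^e)!$.

Replacing one factor of a shuffle by a smaller word of the same length makes each interleaving smaller. It follows that the shuffle of $n_{ie}$ copies of each $\mathfrak l_i^{p^e}$ has largest word $\mathfrak w$, with coefficient
$$c_{\mathfrak w}=\prod_i\frac{n_i!}{\prod_e((p^e)!)^{n_{ie}}}.$$
By Legendre's formula this integer is prime to $p$.

The harmonic product agrees with the shuffle product up to words of smaller depth. So $M_{\mathfrak w}-c_{\mathfrak w}\mathrm{Li}_v(\mathfrak w)$ is an $\mathbb F_p$-combination of values of smaller rearrangements of $\mathfrak w$ and of values of smaller depth.

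Apply Theorem 4.1 to a complete alphabet containing $B$. It shows that the values of the $B$-words of depth $r$ are $\overline K$-independent modulo the span of all values of smaller depth. Hence the $M_{\mathfrak w}$ are $\overline K$-independent. If $B$ is complete they also span $\mathcal L_v$, by induction on the depth and then on the order among the finitely many rearrangements of a word. ∎

Suitable alphabets exist for the following reason.

(∗) *If letters of weight $s$ have $K$-independent values, then so do their images under $\mathrm{Fr}$.*

Indeed, the $p$-th root of a relation among the images would contradict Theorem 4.1(2). We can therefore choose the sets $B_s$ by induction on $s$, so that $B_{ps}$ contains the $p$-th powers of the elements of $B_s$. We order letters first by weight, and within weight $ps$ by any order extending the one transported from weight $s$.

*Proof of Theorem A.* Part (1) is Theorem 4.1(2). By Lemma 2.2, maximal sets $B_s\subset\mathfrak m$ form a complete alphabet, so (2) follows from Theorem 4.1. For (3), apply Theorem 4.2 to the letters $\mathrm{Fr}^j(s,u)$ with $j\geq0$, $p\nmid s$ and $u\in B_s$. They form a free alphabet by (∗). For (4), use (∗) to choose a complete $\mathrm{Fr}$-stable alphabet with all $B_s\subset\mathfrak m$, and apply Theorem 4.2. ∎

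## 5. Comparison with the infinite place

Let $\mathbb T$ and $\mathbb T_\theta$ be the rings of series in $\mathbb C_\infty[[t]]$ that converge on $|t|_\infty\le1$ and on $|t|_\infty\le q$ respectively. Let $\mathbb K$ be the fraction field of $\mathbb T$. The function
$$\Omega=(-\theta)^{-q/(q-1)}\prod_{i\ge1}(1-t/\theta^{q^i})$$
is a unit of $\mathbb T_\theta$ and satisfies $\Omega^{(-1)}=(t-\theta)\Omega$. We normalize $\tilde\pi=1/\Omega(\theta)$. We use two known results.

* The subfield of $\mathbb K$ fixed by twisting is $k$ [Pa, Lemma 3.3.2].
* **The ABP criterion** [ABP, Theorem 3.1.1 and Proposition 3.1.3]. Let $\psi\in\mathbb T^n$ satisfy $\psi^{(-1)}=\Phi\psi$, where $\Phi\in\mathrm{Mat}_n(\overline K[t])$ has determinant a power of $t-\theta$. Then $\psi$ is entire. Every row $\rho\in\overline K^n$ with $\rho\psi(\theta)=0$ equals $P(\theta)$ for some $P\in\overline K[t]^n$ with $P\psi=0$.

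Let $\|\cdot\|_\infty$ be the $\infty$-adic Gauss norm on $F$, and put $\kappa=q^{q/(q-1)}$. Call a word *admissible* if each of its letters $(s,Q)$ satisfies $\|Q\|_\infty<\kappa^s$. Call it *weakly admissible* if this holds for the first letter and $\|Q\|_\infty\le\kappa^s$ holds for the others. Both classes contain $\emptyset$ and are closed under prefixes and harmonic products. Suffixes of admissible words are admissible.

For a polynomial $Q$, the function $Q^{(i)}/\mathbb L_i^s$ is bounded on $|t|_\infty\le q$ by $q^{\deg Q}\kappa^s(\|Q\|_\infty/\kappa^s)^{q^i}$. So for weakly admissible $\mathfrak w$, the sum (2.1) also defines an element $G_\infty(\mathfrak w)\in k\cdot\mathbb T_\theta\subset\mathbb K$. These elements satisfy (2.2) and (2.3). Put $\mathrm{Li}_\infty(\mathfrak w)=G_\infty(\mathfrak w)(\theta)$, which can be computed term by term.

**Proposition 5.1.** *Let $\mathcal P$ be the $\overline K$-span of the numbers $\tilde\pi^j\mathrm{Li}_\infty(\mathfrak w)$, with $j\ge0$ and $\mathfrak w$ weakly admissible. There is a $\overline K$-algebra homomorphism $\phi_v:\mathcal P\to\mathbb C_v$ with*
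$$\phi_v(\tilde\pi)=0,\qquad\phi_v(\mathrm{Li}_\infty(\mathfrak w))=\mathrm{Li}_v(\mathfrak w).$$

*Proof.* By (2.3) it suffices to show that a relation
$$\sum_{0\le j\le J,\ \mathfrak w\in W}c_{j,\mathfrak w}\,\tilde\pi^j\,\mathrm{Li}_\infty(\mathfrak w)=0$$
implies $\sum c_{0,\mathfrak w}\mathrm{Li}_v(\mathfrak w)=0$. By multilinearity we may assume that all letters are polynomial. We may also assume that $W$ is finite and prefix-closed.

Number the pairs $(j,\mathfrak w)$ by $\nu=0,1,\dots$ in order of nondecreasing depth, starting with $(0,\emptyset)$. Put $m_\nu=\Omega^{-j}G_\infty(\mathfrak w)$. Put $m'_\nu=G(\mathfrak w)$ if $j=0$, and $m'_\nu=0$ otherwise. Then $m_0=m_0'=1$. By (2.2) both families satisfy the same equations
$$m_\nu^{(-1)}=(t-\theta)^{-n_\nu}m_\nu+\sum_{\mu<\nu}f_{\nu\mu}m_\mu,\qquad f_{\nu\mu}\in F,$$
where $n_\nu=j+|\mathfrak w|\ge1$ for $\nu\ge1$.

We claim that $m_\nu\mapsto m'_\nu$ extends to an $F$-linear map $\iota$. Suppose that $\iota$ is defined on the span of the $m_\mu$ with $\mu<\nu$. By the equations it commutes there with the twist by $-1$. If $m_\nu$ lies outside this span, extend $\iota$. If it lies inside, then $y=\iota(m_\nu)-m'_\nu\in\overline K((1/t))$ satisfies $y^{(-1)}=(t-\theta)^{-n_\nu}y$. Comparing degrees gives $y=0$. This proves the claim.

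For $n\ge\max n_\nu$, the ABP criterion applies to the column $(\Omega^nm_\nu)_\nu$. It gives $\sum P_\nu m_\nu=0$ with $P_\nu\in\overline K[t]$ and $P_\nu(\theta)=c_\nu$. Apply $\iota$, and evaluate at $\theta$ in $\mathcal S_\theta$. ∎

The next proposition goes in the other direction. It turns each $v$-adic relation into an $\infty$-adic one.

**Proposition 5.2.** *Let $W$ be a finite prefix-closed set of admissible words. There are $\beta_{\mathfrak a}\in K$ for $\mathfrak a\in W$, with $\beta_\emptyset=1$, such that for all $c_{\mathfrak w}\in\overline K$,*
$$\sum_{\mathfrak w\in W}c_{\mathfrak w}\mathrm{Li}_v(\mathfrak w)=0\iff\sum_{\mathfrak w\in W}c_{\mathfrak w}\sum_{\mathfrak w=\mathfrak{ab}}\beta_{\mathfrak a}\,\tilde\pi^{|\mathfrak a|}\,\mathrm{Li}_\infty(\mathfrak b)=0 .$$

*Proof.* The implication $\Leftarrow$ follows by applying $\phi_v$. For the converse, define a matrix $\Psi$ over $\mathbb K$, indexed by $W\times W$, by
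$$\Psi_{\mathfrak w,\mathfrak a}=\begin{cases}\Omega^{-|\mathfrak a|}G_\infty(\mathfrak b)&\text{if }\mathfrak w=\mathfrak{ab},\\0&\text{if }\mathfrak a\text{ is not a prefix of }\mathfrak w.\end{cases}$$
It is triangular and invertible, and (2.2) gives $\Psi^{(-1)}=\Phi_W\Psi$. Its row indexed by $\emptyset$ is the unit vector $e_\emptyset$.

Let $\mathcal N=\{P\in F^W:PG_W=0\}$ be the space of relations among the formal series. It is stable under $P\mapsto P^{(-1)}\Phi_W$, and $e_\emptyset\notin\mathcal N$. Let $\mathcal V\subset\mathbb K^W$ be the $\mathbb K$-span of $\mathcal N\Psi$.

Since $(P\Psi)^{(-1)}=P^{(-1)}\Phi_W\Psi$, the space $\mathcal V$ is stable under twisting. Its basis in reduced echelon form is unique, hence fixed by twisting. So $\mathcal V$ has a basis in $k^W$.

Moreover $e_\emptyset=e_\emptyset\Psi$ is not in $\mathcal V$, because $\mathbb K\mathcal N\cap F^W=\mathcal N$. Hence there is a column $\gamma\in k^W$ with $\mathcal V\gamma=0$ and $\gamma_\emptyset=1$. Put $\beta=\gamma(\theta)$.

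By Corollary 3.3, a $v$-adic relation $c$ equals $P(\theta)$ for some polynomial row $P\in\mathcal N$. Evaluating $P\Psi\gamma=0$ at $t=\theta$ gives the required identity. ∎

*Proof of Theorem B.* We prove it for any set $W$ of admissible words that is closed under deleting the first letter. Let $\mathcal P_W=\overline K[\tilde\pi,\mathrm{Li}_\infty(\mathfrak w):\mathfrak w\in W]$. We must show that the kernel of $\phi_v$ on $\mathcal P_W$ is contained in $\tilde\pi\mathcal P_W$.

Give the $\overline K$-space with basis the admissible words the product $*$. Let $\mathcal C$ be the unital subalgebra generated by $W$. For a letter $y$, let $\partial_y$ be the linear map that sends $y\mathfrak b$ to $\mathfrak b$ and all other words to $0$. The definition of $*$ gives
$$\partial_y(\alpha*\alpha')=\partial_y\alpha*\alpha'+\alpha*\partial_y\alpha'+\sum_{x\diamond x'=y}\partial_x\alpha*\partial_{x'}\alpha',$$
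where only finitely many terms are nonzero. So $\mathcal C$ is stable under every $\partial_y$. It is then stable under each composite $\partial_{\mathfrak a}$ that deletes a prefix $\mathfrak a$.

Every element of $\mathcal P_W$ is congruent modulo $\tilde\pi\mathcal P_W$ to $\mathrm{Li}_\infty(\alpha)$ for some $\alpha\in\mathcal C$. If the element lies in the kernel, then $\mathrm{Li}_v(\alpha)=0$. Apply Proposition 5.2 to the set of prefixes of the words occurring in $\alpha$. It gives
$$\mathrm{Li}_\infty(\alpha)=-\sum_{\mathfrak a\ne\emptyset}\beta_{\mathfrak a}\,\tilde\pi^{|\mathfrak a|}\,\mathrm{Li}_\infty(\partial_{\mathfrak a}\alpha)\ \in\ \tilde\pi\mathcal P_W.\qquad∎$$

## 6. Multiple zeta values

### 6.1. Known results

Let $S_i(s)=\sum a^{-s}$, summed over monic $a\in A$ of degree $i$. Thus $\zeta_A(\mathfrak s)=\sum_{i_1>\dots>i_r\ge0}\prod_jS_{i_j}(s_j)$.

**(Z1)** [AT90, §3.7; AT09]. Define the normalized Anderson–Thakur polynomials $h_s$ by
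$$\sum_{s\ge1}h_sx^{s-1}=\Bigg(1-\sum_{i\ge0}\frac{\prod_{j=1}^i(t^{q^i}-\theta^{q^j})}{\prod_{j=0}^{i-1}(t^{q^i}-t^{q^j})}\,x^{q^i}\Bigg)^{-1}.$$
Then $h_s^{(i)}(\theta)=L_i^sS_i(s)$ for all $i\ge0$. The definition shows that $h_s\in k[\theta^q]$ and $\deg_\theta h_s<sq/(q-1)$.

**(Z2)** $\mathcal Z_\infty$ is a $K$-algebra [Th10], graded by weight [Cha]. Its Hilbert series is $(1-x^q)/(1-x-\dots-x^q)$ [CCM23, IKLNP]. By Carlitz's formula, $\zeta_A(q-1)\in K^\times\tilde\pi^{q-1}$ (see [Th04]).

**(Z3)** [CCM22, summarized in §1.3 there]. Define $\mathrm{Li}^\star_{\mathfrak s}$ like $\mathrm{Li}_{\mathfrak s}$, but summing over $i_1\ge\dots\ge i_r\ge0$. Let $\mathcal D\subset\mathbb C_\infty$ be the $\overline K$-span of $1$ and the $\mathrm{Li}^\star_{\mathfrak s}(\mathbf u)$ for which $\mathbf u\in\mathfrak m\times\mathcal O^{r-1}$ and $(s_1,u_1)\cdots(s_r,u_r)$ is weakly admissible. Then $\overline{\mathcal Z}_\infty\subset\mathcal D$. There is a $\overline K$-linear map $\mathcal D\to\mathbb C_v$ that fixes $1$ and sends each of these series to its $v$-adic sum. It sends $\zeta_A(\mathfrak s)$ to $\zeta_A(\mathfrak s)_v$.

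Put $\mathfrak h_{\mathfrak s}=(s_1,h_{s_1})\cdots(s_r,h_{s_r})$. By (Z1) this word is admissible and $\mathrm{Li}_\infty(\mathfrak h_{\mathfrak s})=\zeta_A(\mathfrak s)$.

A star series is the sum of the non-star series obtained by merging adjacent letters with $\diamond$. Merging preserves the conditions in (Z3). By Lemma 3.1, the map in (Z3) is therefore the restriction of $\phi_v$. Hence
$$\zeta_A(\mathfrak s)_v=\phi_v(\zeta_A(\mathfrak s))=\mathrm{Li}_v(\mathfrak h_{\mathfrak s}).\tag{6.1}$$

### 6.2. Proof of Theorem C (1) and (2)

The kernel of $\phi_v$ on $\mathcal Z_\infty$ contains $\zeta_A(q-1)$, since $\phi_v(\tilde\pi)=0$.

Conversely, let $Z=\sum c_{\mathfrak s}\zeta_A(\mathfrak s)$, with $c_{\mathfrak s}\in K$, lie in the kernel. Prefixes and suffixes of the words $\mathfrak h_{\mathfrak s}$ are words of the same kind. So (6.1) and Proposition 5.2 give a finite sum
$$Z=\sum_{j\ge1}\tilde\pi^jZ_j,\qquad Z_j\in\mathcal Z_\infty\subset K_\infty .$$
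We have $\tilde\pi\in(-\theta)^{1/(q-1)}K_\infty^\times$. So $\tilde\pi^{q-1}\in K_\infty$, and $1,\tilde\pi,\dots,\tilde\pi^{q-2}$ are linearly independent over $K_\infty$. As $Z\in K_\infty$, it follows that
$$Z=\sum_{j\ge1,\ (q-1)\mid j}\tilde\pi^jZ_j\ \in\ \zeta_A(q-1)\,\mathcal Z_\infty .$$
This proves (1) over $K$.

Write an element of $\overline{\mathcal Z}_\infty$ as $\sum\lambda_iY_i$, with $Y_i\in\mathcal Z_\infty$ and with $\lambda_i\in\overline K$ linearly independent over $K$. By Theorem A, $\mathcal L_v$ and $\overline K$ are linearly disjoint over $K$. So if $\phi_v$ kills the element, it kills each $Y_i$. This proves (1) over $\overline K$.

Part (2) follows from (1) and (Z2), because $\zeta_A(q-1)$ is a nonzero element of weight $q-1$ in a graded domain. ∎

### 6.3. Proof of Theorem C (3) and (4)

Put $X=\theta^q$ and
$$R_s=\{Q\in k[X]:\deg_XQ<s/(q-1)\},\qquad C_s=\{X^j:\epsilon(s)\le j<s/q\}\subset R_s .$$
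Let $C$ be the alphabet given by the sets $C_s$. Degrees in this subsection are degrees in $X$.

**Lemma 6.1.** *Every $Q\in R_s$ is a $k$-linear combination of $C_s$ plus an element $\delta_sf$, where $f\in k[\theta]$ and both $f^{(1)}$ and $(t-\theta)^sf$ are polynomials in $X$ of degree at most $s/(q-1)$.*

*Proof.* Put $m=\lceil s/q\rceil$, $e=qm-s$ and $n=s/(q-1)$. For $g\in k[X]$ of degree $i\le n-m$, put $f=(t-\theta)^eg(X)$. Then
$$(t-\theta)^sf=(t^q-X)^mg(X),\qquad f^{(1)}=(t-X)^eg(X^q).$$
The first polynomial has degree $m+i\le n$. The second has degree $q(m+i)-s\le m+i$, with equality only if $m+i=n$. So $f$ is of the permitted kind. Write
$$\Delta g=\delta_sf=(t-X)^eg(X^q)-(t^q-X)^mg(X).$$

For $m+i<n$, the polynomial $\Delta X^i\in\mathbb F_q[t][X]$ has degree $m+i$ and leading coefficient $\pm1$. These polynomials reduce every $Q\in R_s$ to degree less than $m$. This proves the lemma when $(q-1)\nmid s$.

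Now let $(q-1)\mid s$, so that $n\ge m$ is an integer. It remains to eliminate the monomial $1$. Since $e-m=(q-1)(m-n)$, we have $(-1)^e=(-1)^m$ in $\mathbb F_q$. Hence $\Delta X^{n-m}$ has degree less than $n$. Reducing it as above gives a monic $g\in\mathbb F_q[t][X]$ of degree $n-m$ with $\deg\Delta g<m$.

Specialize to $t=1$. The leading coefficients $\pm1$ survive. So $g|_{t=1}$ is the only monic polynomial of degree $n-m$ whose image under $\Delta|_{t=1}$ has degree less than $m$. But $e+q(n-m)=n$, so
$$\Delta|_{t=1}(X-1)^{n-m}=\big((-1)^e-(-1)^m\big)(X-1)^n=0 .$$
Thus $g|_{t=1}=(X-1)^{n-m}$, and so $g(0)\ne0$. The constant term of $\Delta g$ is $(t^e-t^{qm})g(0)\ne0$. Therefore $\Delta g$ eliminates the monomial $1$. ∎

Let $\mathcal Y_w$ be the $K$-span of the values of the words of weight $w$ whose letters $(s,Q)$ all have $Q\in R_s$. By (Z1) and (6.1), $\mathcal Z_{v,w}\subset\mathcal Y_w$.

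Take $f$ as in Lemma 6.1 and $Q'\in R_{s'}$. Then $Q'f^{(1)}$ and $Q'(t-\theta)^sf$ lie in $R_{s+s'}$, so the merged letters in (2.4) are of the same type. By Lemma 6.1, (2.4) and induction on the depth, $\mathcal Y_w$ is spanned by the values of the $C$-words of weight $w$.

Since $\#C_s=\lceil s/q\rceil-\epsilon(s)$, we have
$$1-\sum_{s\ge1}\#C_s\,x^s=\frac1{1-x^{q-1}}-\frac{x}{(1-x)(1-x^q)}=\frac{1-x-\dots-x^q}{(1-x^{q-1})(1-x^q)}.$$
The reciprocal of this series counts the $C$-words by weight. By part (2), the number of $C$-words of weight $w$ is exactly $\dim\mathcal Z_{v,w}$. Hence $\mathcal Z_{v,w}=\mathcal Y_w$, and the values of these words form a basis. This proves (3).

In particular, the values of the letters $(s,Q)$ with $Q\in R_s$ form a space of dimension $\#C_s$. If $Q\in R_s$ then $Q^p\in R_{ps}$. So by (∗) there is a free $\mathrm{Fr}$-stable alphabet $B$ with $B_s\subset R_s$ and $\#B_s=\#C_s$. Theorem 4.2 then gives a graded polynomial subring of $\mathcal Z_v$ with the same Hilbert series as $\mathcal Z_v$. The two rings are equal, which proves (4). ∎

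### 6.4. Proof of Corollary D

Let $(q-1)\nmid s$. If $\zeta_A(s)_v=0$, then Proposition 5.2 gives $\zeta_A(s)\in K\tilde\pi^s\cap K_\infty=\{0\}$. This is impossible, since $|\zeta_A(s)|_\infty=1$. So the alphabet $\{(s,h_s):(q-1)\nmid s\}$ is free.

Next we show that $h_{ps}=h_s^p$. View the difference as a polynomial in $\theta$ over $k$, and transport its coefficients to $K$ by $t\mapsto\theta$. By (Z1) and $S_i(ps)=S_i(s)^p$, the resulting polynomial vanishes at every $\theta^{q^i}$, so it is zero. Thus the alphabet is $\mathrm{Fr}$-stable. Order it by weight. Theorems 4.1 and 4.2 give the assertions for $\zeta_A(\mathfrak s)_v$.

For Thakur's values, put
$$\tilde h_s=h_s-v(t)^{-s}\,h_s^{(-d)}\prod_{j=0}^{d-1}(t-\theta^{q^{-j}})^s\ \in R .$$
By (Z1),
$$\tilde h_s^{(i)}(\theta)/L_i^s=S_i(s)-\varpi^{-s}S_{i-d}(s)=\tilde S_i(s),$$
where $S_{i-d}(s)=0$ for $i<d$.

Modulo $k\mathfrak m$ we have $\prod_{j<d}(t-\theta^{q^{-j}})\equiv v(t)$ and $h_s^{(-d)}\equiv h_s$. Hence $\tilde h_s\in k\mathfrak m$. Multilinearity and Lemma 3.1 then allow evaluation term by term:
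$$\zeta^{\rm Th}_v(\mathfrak s)=\mathrm{Li}_v\big((s_1,\tilde h_{s_1})\cdots(s_r,\tilde h_{s_r})\big).$$

Every $Q\in R$ is congruent to $(t-\theta)^sQ^{(-1)}$ modulo $\delta_sR$. Applying this $d$ times gives $\tilde h_s\equiv(1-v(t)^{-s})h_s$. So $\zeta_v^{\rm Th}(s)=(1-\varpi^{-s})\zeta_A(s)_v\neq0$ when $(q-1)\nmid s$. Also $\tilde h_{ps}=\tilde h_s^{\,p}$. The alphabet $\{(s,\tilde h_s):(q-1)\nmid s\}$ is therefore free and $\mathrm{Fr}$-stable, and Theorems 4.1 and 4.2 apply again. ∎

## References

[ABP] G. W. Anderson, W. D. Brownawell, M. A. Papanikolas, *Determination of the algebraic relations among special Γ-values in positive characteristic*, Ann. of Math. 160 (2004).

[AE] Adam, Estienne, preprint, viXra (2026), as cited in [Ts].

[AT90] G. W. Anderson, D. S. Thakur, *Tensor powers of the Carlitz module and zeta values*, Ann. of Math. 132 (1990).

[AT09] G. W. Anderson, D. S. Thakur, *Multizeta values for $\mathbb F_q[t]$, their period interpretation, and relations between them*, IMRN (2009).

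[Cha] C.-Y. Chang, *Linear independence of monomials of multizeta values in positive characteristic*, Compos. Math. 150 (2014).

[CCM22] C.-Y. Chang, Y.-T. Chen, Y. Mishiba, *Algebra structure of multiple zeta values in positive characteristic*, Camb. J. Math. 10 (2022); arXiv:2007.08264.

[CCM23] C.-Y. Chang, Y.-T. Chen, Y. Mishiba, *On Thakur's basis conjecture for multiple zeta values in positive characteristic*, Forum Math. Pi 11 (2023).

[CM] C.-Y. Chang, Y. Mishiba, *On a conjecture of Furusho over function fields*, Invent. Math. 223 (2021).

[CY] C.-Y. Chang, J. Yu, *Determination of algebraic relations among special zeta values in positive characteristic*, Adv. Math. 216 (2007).

[Che] Y.-T. Chen, *A $v$-adic variant of Anderson–Brownawell–Papanikolas linear independence criterion and its application*, arXiv:2308.05825.

[IKLNP] B.-H. Im, H. Kim, K. N. Le, T. Ngo Dac, L. H. Pham, *Zagier–Hoffman's conjectures in positive characteristic*, Forum Math. Pi 12 (2024).

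[La] L. Lai, *A polynomial basis for the multizeta algebra in positive characteristic*, arXiv:2609.24773.

[Ma] D. Matsuzuki, *Algebraic independence of $v$-adic Carlitz multiple polylogarithms via period interpretations*, arXiv:2611.25267.

[Mi] Y. Mishiba, *Involution on a quotient space of multiple zeta values in positive characteristic*, arXiv:2601.00300.

[Pa] M. A. Papanikolas, *Tannakian duality for Anderson–Drinfeld motives and algebraic independence of Carlitz logarithms*, Invent. Math. 171 (2008).

[Ra] D. E. Radford, *A natural ring basis for the shuffle algebra and an application to group schemes*, J. Algebra 58 (1979).

[Re] C. Reutenauer, *Free Lie Algebras*, Oxford University Press, 1993.

[Th04] D. S. Thakur, *Function Field Arithmetic*, World Scientific, 2004.

[Th10] D. S. Thakur, *Shuffle relations for function field multizeta values*, IMRN (2010).

[Ts] H.-C. Tsui, *Graded structures of $v$-adic Carlitz multiple polylogarithms and $v$-adic multiple zeta values*, arXiv:2610.25063.

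[Yu] J. Yu, *Transcendence and special zeta values in characteristic $p$*, Ann. of Math. 134 (1991).
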